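\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\coker}{coker}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}{Remark}

\title{\sffamily\bfseries Effective realization of $2$-class groups of quadratic fields}
\author{Claude}
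\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Cohen--Lenstra--Gerth heuristic suggests that a finite abelian $2$-group $A$ occurs as $2\Cl(\Q(\sqrt D))[2^\infty]$ for a discriminant $D$ of size polynomial in $|\Aut(A)|$. We prove this for groups of bounded exponent, unconditionally and for both signs of $D$. The bound obtainable from Smith's theorem is at best doubly exponential. In particular, for every $k$ the $2^k$-rank is infinitely often $\gg_k\sqrt{\log|D|}$, which is the maximal order suggested by the heuristic for $k\geq2$.

For the proof we lift the R\'edei matrix to a $2$-adic matrix, using a randomly chosen presentation of a Galois group. In a suitable family, the part of this matrix that carries the class group is equidistributed, with a power saving that is uniform in the size of the matrix.
\end{abstract}

\section{Introduction}
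In $1983$ Cohen and Lenstra \cite{CL} conjectured that a finite abelian group of odd prime power order occurs as a Sylow subgroup of imaginary quadratic class groups with frequency inversely proportional to its number of automorphisms. For real quadratic fields one also divides by the order of the group. Friedman and Washington \cite{FW} then recognized the first of these laws as that of the cokernel of a large random $p$-adic matrix. A recent survey of the subject is \cite{Ellenberg}.

Write $\Cl(D)$ for the narrow class group of the quadratic field of discriminant $D$. Genus theory determines $\Cl(D)[2]$, and Gerth \cite{Gerth,Gerth2} proposed to apply the heuristic to $2\Cl(D)[2^\infty]$. By a theorem of R\'edei \cite{Redei}, the rank of this group can be read off from a matrix of Legendre symbols. Gerth computed its distribution for a fixed number of ramified primes and took the limit as this number grows. Koymans and Pagano \cite{KP} proved that the limit is approached exponentially fast, and Fouvry and Kl\"uners \cite{FK} found the distribution of the rank over all discriminants.

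In $2017$ Smith \cite{Smith} established Gerth's conjecture for imaginary quadratic fields. His method has since been developed much further, see \cite{Smith2} and \cite{KP2}. These are theorems about a \emph{fixed} group $A$. For discriminants up to $X$ their error terms save less than any power of $\log\log X$, so the bound they give for the first occurrence of $A$ is at best doubly exponential in $|\Aut(A)|$. There are also explicit constructions for special groups, such as those of Dominguez, Miller and Wong \cite{DMW} and of Lopez \cite{Lopez}, in which $2\Cl(D)[2^\infty]$ is cyclic.

The heuristic, however, is routinely used in a much wider range. An event of probability about $1/|\Aut(A)|$ ought to happen among the first $|\Aut(A)|$ or so discriminants. This is how one guesses which groups will turn up in a table, or how large the rank of a class group can be. The situation is comparable to that of primes in arithmetic progressions, where Smith's theorem plays the role of Dirichlet's. In this paper we prove an analogue of Linnik's theorem.

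Let $N^{\pm}(A,X)$ be the number of quadratic fields with $0<\pm D\leq X$ and $2\Cl(D)[2^\infty]\cong A$.

\begin{theorem}\label{main}
There is an absolute, effectively computable constant $C$ with the following property. Let $A$ be a non-trivial finite abelian $2$-group of exponent $E$, and put
\[
H:=\big(2\,|\Aut(A)|\big)^{E^C}.
\]
Then for both signs and all $X\geq H$ we have
\[
N^\pm(A,X)\geq\frac{X}{H\log X}.
\]
In particular there are a real and an imaginary quadratic field with $2\Cl(D)[2^\infty]\cong A$ and $|D|\leq H$.
\end{theorem}

Recall that the $2^k$-rank of $\Cl(D)$ is $\dim_{\FF_2}2^{k-1}\Cl(D)/2^k\Cl(D)$. The heuristic gives $4$-rank $r$ a probability of about $2^{-r^2}$. For $k\geq2$ one therefore expects the $2^k$-rank to be $O(\sqrt{\log|D|})$. Taking $A=(\Z/2^{k-1}\Z)^r$ in Theorem \ref{main} shows that this order of magnitude is attained.

\begin{corollary}\label{rank}
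There is an absolute constant $c>0$ such that for every $k\geq2$ there are infinitely many real and infinitely many imaginary quadratic fields for which the $2^k$-rank of $\Cl(D)$ is at least $c^k\sqrt{\log|D|}$.
\end{corollary}

Let us say what we do not prove. Our bound is polynomial in $|\Aut(A)|$ only when $E$ is bounded, and its exponent is far from the heuristic one. Already for cyclic groups, the construction in \cite{DMW} needs $\log|D|\gg E$. Our count loses a factor $\log X$, so for fixed $A$ and $X\to\infty$ it is weaker than Smith's theorem. Finally, the optimality of Corollary \ref{rank} remains conjectural.

We now describe the proof. Let $r$ be the rank of $A$. We must detect an event of probability $2^{-O_E(r^2)}$ with discriminants of size $2^{O_E(r^2)}$, so we need to save a power of $|D|$. But $D$ has more than $r$ prime factors, so most of them are far smaller than any fixed power of $|D|$.

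In Section \ref{sMatrix} we write $2\Cl(D)[2^\infty]$ as the cokernel of a $2$-adic lift of the R\'edei matrix, whose rows are Fox derivatives of Frobenius elements. This description is classical in essence; see Koch \cite{Koch}, Waldspurger \cite{Waldspurger} and Morishita \cite{Morishita}. The matrix depends on a presentation of a Galois group, and we choose that presentation \emph{at random}. In Section \ref{sBox} we bound the Fourier coefficients of the law of the matrix by differencing over a cube of primes. The use of such cubes, and the wreath product extensions that result, are due to Smith \cite{Smith}. Koymans and Smith \cite{KS} have used a trilinear large sieve for R\'edei symbols in a similar spirit. In Smith's method one has to restrict to cubes for which the wreath product extension exists. With a random presentation this is unnecessary, since the other cubes contribute zero on average.

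Differencing leaves us with character sums over the small prime factors of $D$, which we estimate by the large sieve in Section \ref{sSieve}. Each of these sums saves very little. We therefore choose a R\'edei matrix whose left kernel is a good error-correcting code. Then at least $r$ of the sums cancel simultaneously, and together they save a power of $|D|$. The resulting equidistribution statement is Theorem \ref{equi}, from which Theorem \ref{main} follows at once.

\section{A $2$-adic R\'edei matrix}\label{sMatrix}
\subsection{Presentations}
Let $S$ be a finite set of odd primes. Let $G_S$ be the Galois group of the maximal pro-$2$-extension of $\Q$ unramified outside $S\cup\{\infty\}$, and let $\cF$ be the free pro-$2$-group on symbols $x_p$, $p\in S$. For $p\in S$ the maximal pro-$2$-quotient of $G_{\Q_p}$ has generators $\tau,\phi$ and the single relation $\phi\tau\phi^{-1}=\tau^p$, where $\tau$ generates inertia and $\phi$ is a Frobenius element. A choice of place above $p$ gives images $\tau_p,\phi_p\in G_S$. Every quadratic field ramifies at a finite prime, so the $\tau_p$ generate $G_S$ modulo its Frattini subgroup. Hence
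\[
\pi:\cF\to G_S,\qquad x_p\mapsto\tau_p,
\]
is surjective. By a \emph{presentation} we mean a choice of the pairs $(\tau_p,\phi_p)$ together with elements $y_p\in\pi^{-1}(\phi_p)$. We also let $y_\infty\in\cF$ be any lift of a complex conjugation.

The next lemma is a form of Koch's theorem \cite[Chapter 11]{Koch}.

\begin{lemma}\label{koch}
Let $T\subseteq S$ and $v_0\in T\cup\{\infty\}$. Let $h$ be a continuous homomorphism from $\cF$ to a finite $2$-group $W$, with $h(x_p)=1$ for $p\notin T$. Assume that $h(y_px_py_p^{-1})=h(x_p)^p$ for all $p\in T\setminus\{v_0\}$, and that $h(y_\infty)^2=1$ if $v_0\neq\infty$. Then $h$ factors through $\pi$.
\end{lemma}

\begin{proof}
We use induction on $|W|$. Let $Z\subseteq W$ be central of order $2$. Then $h\bmod Z$ equals $\bar\rho\circ\pi$ for some $\bar\rho:G_S\to W/Z$. The obstruction to lifting $\bar\rho$ to a homomorphism $G_\Q\to W$ lies in $\mathrm{Br}(\Q)[2]$. It vanishes at the primes outside $T$, where $\bar\rho$ is unramified. It vanishes at the other places different from $v_0$, because $h(x_p)$, $h(y_p)$ and $h(y_\infty)$ provide local lifts. By reciprocity and the Hasse principle it is zero, so there is a lift $\rho$.

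At a prime $p\notin S$ the restriction of $\rho$ to $G_{\Q_p}$ differs from an unramified lift by a quadratic character. On inertia this character agrees with a global quadratic character unramified at the other finite primes. After twisting, $\rho$ thus factors through $G_S$. For each $p\in S$ with $\rho(\tau_p)\neq h(x_p)$ we twist once more, by the quadratic character of conductor $p$. Then $\rho\circ\pi=h$.
\end{proof}

Embed $\cF$ in the ring of non-commutative power series over $\Z_2$ by $x_p\mapsto1+T_p$. For $y\in\cF$ and $a_1,\dots,a_\nu\in S$, let $\mu(a_1,\dots,a_\nu;y)$ be the coefficient of $T_{a_1}\cdots T_{a_\nu}$ in $y$. Let $\Lambda$ be $\Z_2$ or a finite commutative local ring with residue field $\FF_2$, and let $\theta:\cF\to\Lambda^\times$ be a continuous character. A \emph{$\theta$-cocycle} is a continuous map $\psi:\cF\to\Lambda$ with $\psi(yy')=\psi(y)+\theta(y)\psi(y')$. Its values on the $x_p$ may be prescribed freely, and
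\begin{equation}\label{fox}
\psi(y)=\sum_{\nu\geq0}\ \sum_{a_1,\dots,a_\nu,a\in S}\mu(a_1,\dots,a_\nu,a;y)\,\psi(x_a)\prod_{i=1}^\nu(\theta(x_{a_i})-1).
\end{equation}
This formula of Fox calculus \cite{Fox} follows by evaluating the series of $y$ in the representation $\left(\begin{smallmatrix}\theta&\psi\\0&1\end{smallmatrix}\right)$.

\subsection{The class group as a cokernel}
Let $p_0,\dots,p_n\in S$ be distinct primes congruent to $3$ modulo $4$, and put $D:=\prod_{s=0}^n(-p_s)$. Thus $D<0$ if and only if $n$ is even. Let $\chi:\cF\to\{\pm1\}$ be the pullback of the character of $\Q(\sqrt D)$. It is $-1$ on the $x_{p_s}$ and $1$ on the other generators. Let $\psi_t:\cF\to\Z_2$ be the $\chi$-cocycle that is $1$ on $x_{p_t}$ and $0$ on the other generators.

\begin{definition}
The \emph{$2$-adic R\'edei matrix} $M=(M_{st})_{0\leq s,t\leq n}$ has entries $M_{st}:=\psi_t(y_{p_s})$ for $s\neq t$, and all its row sums are zero. For any matrix with this index set, the superscript $\flat$ means that we delete column $0$, and that we also delete row $0$ if $n$ is even.
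\end{definition}

By equation (\ref{fox}) we have for $s\neq t$
\begin{equation}\label{expansion}
M_{st}=\sum_{\nu\geq0}(-2)^\nu\sum_{0\leq t_1,\dots,t_\nu\leq n}\mu(p_{t_1},\dots,p_{t_\nu},p_t;y_{p_s}).
\end{equation}
Modulo $2$ this is the exponent sum of $x_{p_t}$ in $y_{p_s}$, so that $(-1)^{M_{st}}=\big(\frac{p_s}{p_t}\big)$. Hence $M\bmod2$ is the usual R\'edei matrix of $D$, and it does not depend on the presentation. For a matrix $B$ over $\Z_2$ with $m$ columns, we write $\coker(B)$ for the quotient of $\Z_2^m$ by the row span of $B$.

\begin{proposition}\label{coker}
For every presentation we have $2\Cl(D)[2^\infty]\cong\coker(M^\flat)$.
\end{proposition}

\begin{proof}
The Galois group over $\Q$ of the narrow Hilbert $2$-class field is $\Cl(D)[2^\infty]\rtimes\langle\tau_{p_0}\rangle$, with $\tau_{p_0}$ acting by inversion. So each character $\Cl(D)\to\Q_2/\Z_2$ extends uniquely to a $\chi$-cocycle $\psi:G_S\to\Q_2/\Z_2$ that vanishes on $\tau_{p_0}$ and on the $\tau_p$ with $p\nmid D$. Conversely, such a cocycle defines a homomorphism $(\psi,\chi)$ to a finite dihedral $2$-group, in which each $\tau_{p_s}$ maps to a reflection. Its restriction to $\Q(\sqrt D)$ is therefore unramified at all finite places, and is a character of $\Cl(D)$.

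On $\cF$ the cocycles with this vanishing property are the maps $\psi=\sum_{t=1}^n\psi_t\xi_t$ with $\xi\in(\Q_2/\Z_2)^n$. We have to decide when $h:=(\psi,\chi)$ factors through $\pi$. Since $h(x_{p_s})$ has order $2$, the relation at $p_s$ says that $h(y_{p_s})$ commutes with $h(x_{p_s})$. Let $\tilde y_s$ be the element of $\{y_{p_s},y_{p_s}x_{p_s}\}$ on which $\chi$ is trivial. Then the relation is equivalent to $2\psi(\tilde y_s)=0$. For $t\neq s$ we have $\psi_t(\tilde y_s)=M_{st}$. The same holds for $t=s$, because $\sum_{t=0}^n\psi_t=(1-\chi)/2$. So the relation at $p_s$ reads $2\sum_{t=1}^nM_{st}\xi_t=0$.

If $D>0$, we apply Lemma \ref{koch} with $v_0=\infty$. If $D<0$, then $h(y_\infty)$ is a reflection and we apply it with $v_0=p_0$. In both cases the dual of $\Cl(D)[2^\infty]$ is $\{\xi:2M^\flat\xi=0\}$. Hence $\Cl(D)[2^\infty]\cong\coker(2M^\flat)$, and the proposition follows.
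\end{proof}

\subsection{Random presentations}
A \emph{random presentation} is obtained in two steps. Starting from any choice of the pairs $(\tau_p,\phi_p)$, we conjugate each pair by its own Haar random element $g_p\in G_S$, independently for $p\in S$. This determines $\pi$. We then choose the $y_p$ independently, each according to Haar measure on the coset $\pi^{-1}(\phi_p)$ of $\ker\pi$.

For $\Sigma\subseteq S$, let $\cF_\Sigma$ be the quotient of $\cF$ obtained by killing the $x_p$ with $p\notin\Sigma$. Let $\bar y_p\in\cF_\Sigma$ be the image of $y_p$, and let $\pi_\Sigma:\cF_\Sigma\to G_\Sigma$ be the map induced by $\pi$.

\begin{lemma}\label{random}
Condition on $(g_p)_{p\in\Sigma}$. Then $\pi_\Sigma$ is fixed and the $\bar y_p$, $p\in S$, are independent. For $p\notin\Sigma$, the element $\bar y_p$ is distributed as $wfw^{-1}w_0$. Here $f$ is any lift of a Frobenius element at $p$ in $G_\Sigma$, and $w\in\cF_\Sigma$ and $w_0\in\ker\pi_\Sigma$ are independent and Haar random.
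\end{lemma}

\begin{proof}
The map $\pi_\Sigma$ only involves the $\tau_p$ with $p\in\Sigma$. The kernel of $G_S\to G_\Sigma$ is the closed normal subgroup generated by the other $\tau_p$, which is the image of $\ker(\cF\to\cF_\Sigma)$. Therefore $\ker\pi$ surjects onto $\ker\pi_\Sigma$. Given all the $g_p$, the elements $\bar y_p$ are thus independent, and $\bar y_p$ is Haar distributed on the fibre of $\pi_\Sigma$ over the image of $\phi_p$. For fixed $\pi_\Sigma$ this law depends on $g_p$ alone. Averaging over the independent elements $g_p$ with $p\notin\Sigma$ gives the lemma.
\end{proof}

\section{Two large sieve estimates}\label{sSieve}
Let $\cP(Z)$ be the set of primes $p\equiv3\bmod4$ in $(Z,2Z]$. We always take $Z$ so large that $|\cP(Z)|\geq Z/(4\log Z)\geq Z^{3/4}$, and we write $\EE$ for averages. All implied constants are absolute and effective.

We call an irreducible complex representation of $G_\Q$ \emph{admissible} if its image is a finite $2$-group and it is unramified at $2$. Its \emph{radical} is the product of its finite ramified primes. Our first estimate shows that few admissible representations are biased on $\cP(Z)$, even when the radical is much larger than $Z$. The proof is Linnik's method of high moments, in the form used by Duke and Kowalski \cite{DK}; see also \cite{TZ}. We give it in full because we need uniformity in all parameters.

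\begin{lemma}\label{sieve}
There is an absolute constant $C_1$ such that the following holds. Let $m,t\geq1$ be integers and let $0<\delta\leq1/40$. Assume that $\log Y\geq\max(t,(m/\delta)^{C_1})$ and $Y\leq Z\leq Y^2$. Then there are at most $Y^{32\delta m^2t}$ isomorphism classes of admissible representations $\rho$, of dimension at most $m$ and radical at most $Y^t$, that are unramified at the primes of $\cP(Z)$ and satisfy
\[
\big|\EE_{p\in\cP(Z)}\tr\rho(\Frob_p)\big|\geq Y^{-\delta}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal B$ be a finite set of such classes, and put $\cP:=\cP(Z)$, $\ell:=8m^2t$ and $N:=(2Z)^\ell$. For $\rho\in\mathcal B$ define a totally multiplicative function $a_\rho$ by $a_\rho(p):=\tr\rho(\Frob_p)$ if $p>16m^4$ is unramified, and $a_\rho(p):=0$ otherwise. Set
\[
\Delta(\rho,\rho'):=\sum_{u\geq1}a_\rho(u)\overline{a_{\rho'}(u)}\,e^{-u/N}.
\]
With $\sigma:=1+1/\log N$ we have $e^{-u/N}\leq(N/u)^\sigma$, and hence
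\[
\Delta(\rho,\rho)\leq N^\sigma\zeta(\sigma)^{2m^2}\leq eN(2\log N)^{2m^2}.
\]

Now let $\rho\not\cong\rho'$, and write
\[
\sum_{u\geq1}a_\rho(u)\overline{a_{\rho'}(u)}\,u^{-w}=L(w,\rho\otimes\overline{\rho'})\prod_pH_p(w).
\]
Suppose that $\mathrm{Re}(w)\geq3/4$. If $p>16m^4$ is unramified in both representations, then $\log H_p(w)=O(m^4p^{-3/2})$. For the other primes we have $|H_p(w)|\leq(1+p^{-3/4})^{m^2}$, which is at most $p^{1/4}$ when $p>16m^4$. So the product of the $H_p$ is holomorphic and at most $e^{O(m^6)}Y^{t/2}$ in absolute value.

The representation $\rho\otimes\overline{\rho'}$ factors through a finite $2$-group and has no trivial constituent. Since $2$-groups are monomial, its $L$-function is a product of entire Hecke $L$-functions, of total degree at most $m^2$. The ramification is tame, so the conductor is at most $Y^{2tm^2}$. The convexity bound \cite{Rademacher} gives
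\[
|L(\tfrac34+iy,\rho\otimes\overline{\rho'})|\leq e^{O(m^2)}\big(Y^{2t}(2+|y|)\big)^{m^2/4}.
\]
We apply Mellin inversion and move the contour to $\mathrm{Re}(w)=3/4$. As $N\geq Y^\ell$, this yields
\[
|\Delta(\rho,\rho')|\leq e^{O(m^6)}N^{3/4}Y^{m^2t}\leq e^{O(m^6)}NY^{-\ell/8}.
\]

Next write $(\sum_{p\in\cP}a_\rho(p))^\ell=\sum_{u\leq N}b(u)a_\rho(u)$, where $b(u)$ counts the ordered factorizations of $u$ into $\ell$ primes of $\cP$. Then $\sum_ub(u)^2\leq\ell!\,|\cP|^\ell$. In any Hilbert space one has
\[
\sum_i|\langle v,v_i\rangle|^2\leq\|v\|^2\max_i\sum_j|\langle v_i,v_j\rangle|.
\]
We apply this to the sequences $b(u)e^{u/2N}$ and $a_\rho(u)e^{-u/2N}$, and obtain
\[
|\mathcal B|\,(Y^{-\delta}|\cP|)^{2\ell}\leq\ell!\,|\cP|^\ell N\Big(e^2(2\log N)^{2m^2}+|\mathcal B|\,e^{O(m^6)}Y^{-\ell/8}\Big).
\]
If $C_1$ is large, then $\ell!\,N|\cP|^{-\ell}\leq(16\ell\log Y)^\ell\leq Y^{\delta\ell}$ and $e^{O(m^6)}Y^{(3\delta-1/8)\ell}\leq1/2$. It follows that
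\[
|\mathcal B|\leq2e^2(2\log N)^{2m^2}Y^{3\delta\ell}\leq Y^{4\delta\ell},
\]
as claimed.
\end{proof}

For primes much larger than the conductor we need an estimate with no logarithmic loss.

\begin{lemma}\label{logfree}
Summing over odd squarefree $d$, we have
\[
\sum_{d\leq Z^{1/4}}\Big|\EE_{p\in\cP(Z)}\Big(\frac pd\Big)\Big|^2\ll1.
\]
\end{lemma}

\begin{proof}
The inequality of Bombieri and Davenport \cite[Th\'eor\`eme 8]{Bombieri} states that
\[
\sum_{d\leq Q}\log\frac Qd\sum_{\substack{\chi\bmod d\\\text{primitive}}}\Big|\sum_{u\leq N}a_u\chi(u)\Big|^2\ll(N+Q^2)\sum_{u\leq N}|a_u|^2,
\]
provided that $a_u=0$ whenever $u$ has a prime factor at most $Q$. Take $N=2Z$ and $Q=Z^{1/2}$, and let $a_u$ be the indicator function of $\cP(Z)$.
\end{proof}

\section{Cokernel distributions in a box of primes}\label{sBox}
\subsection{The box}
Fix integers $r,k\geq1$ and a sign, and put $E:=2^k$. Let $n\in\{18r+k+1,18r+k+2\}$ be even for the negative sign and odd for the positive sign. We put $r':=r$ in the first case and $r':=r+1$ in the second. Define
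\[
K:=304E^3,\qquad\delta:=\frac1{64E^2K},\qquad\eta:=\frac\delta{8E},\qquad Y:=\exp(E^{C_0}r),
\]
where $C_0$ is a sufficiently large absolute constant. Note that $E\geq2$ and $n\leq11Er$. We shall use without comment finitely many inequalities of the form $\exp(E^{O(1)}r)\leq Y$ or $\exp(E^{O(1)}r^2)\leq Y^r$, all of which hold once $C_0$ is large.

We define $Y_0,\dots,Y_n$ recursively, writing $\Pi_s:=\prod_{t\leq s}2Y_t$. Put
\[
Y_s:=2^sY\quad(0\leq s\leq18r),\qquad Y_s:=\Pi_{s-1}^4\quad(18r<s<n),
\]
and let $Y_n$ be any number with $Y_n\geq\Pi_{n-1}^4$. The sets $\cP_s:=\cP(Y_s)$ are disjoint. For $s\leq18r$ their elements are at most $Y^2$, so that $\Pi_{18r}\leq Y^{38r}$. Since $\Pi_s\leq\Pi_{s-1}^8$ for $18r<s<n$, we have
\begin{equation}\label{sizes}
\Pi_{n-1}\leq Y^{Kr},\qquad\text{and also}\qquad|\cP_s|\geq Y^{3r}\ \text{ for }s>18r.
\end{equation}

Let $S$ be the union of the $\cP_s$. Our probability space consists of a uniformly random point $(p_0,\dots,p_n)$ of the box $\cP_0\times\dots\times\cP_n$ and an independent random presentation of $G_S$. We stress that one presentation serves all points of the box. Thus, for a given presentation, each term in equation (\ref{expansion}) depends only on the primes displayed in it.

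\subsection{A R\'edei matrix with spread out kernel}
In this section a \emph{R\'edei matrix} is a matrix $R=(R_{st})_{0\leq s,t\leq n}$ over $\FF_2$ with zero row sums and $R_{st}+R_{ts}=1$ for $s\neq t$. By quadratic reciprocity $M\bmod2$ is of this form. Put
\[
J:=\{1,\dots,2r\},\qquad I:=\{2r+1,\dots,18r\}.
\]

\begin{lemma}\label{code}
There is a R\'edei matrix $R$ with the following properties. The right kernel $V$ of $R^\flat$ has dimension $r$ and is supported on $J$. The left kernel $U$ of $R^\flat$ has dimension $r'$ and is supported on $I$. Every non-zero vector of $U$ has at least $r$ non-zero entries.
\end{lemma}

\begin{proof}
We begin with the Gilbert--Varshamov argument. Take a maximal subspace of $\FF_2^{8r}$ whose non-zero vectors have weight at least $r$. Each of its cosets contains a vector of weight less than $r$, and there are at most $(8e)^r<2^{5r}$ such vectors. So its dimension is at least $3r\geq r'$. Choose an $r'$-dimensional subspace of it and write every coordinate twice, which gives $U\subseteq\FF_2^I$. Doubling the coordinates of $\FF_2^r$ gives $V\subseteq\FF_2^J$.

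For even $n$ we work in $\FF_2^{\{1,\dots,n\}}$ and put $V':=V$. For odd $n$ we work in $\FF_2^{\{0,\dots,n\}}$ and let $V'$ be spanned by $V$ and the all-one vector. In both cases the dimension is even, so the alternating form $\Omega(x,y):=\sum_{s\neq t}x_sy_t$ is non-degenerate. The vectors of $U\oplus V'$ have even weight and are mutually orthogonal for the standard inner product. Hence $U\oplus V'$ is totally isotropic for $\Omega$, and bases $(u_a)$ of $U$ and $(v_a)$ of $V'$ extend to a symplectic basis. This decomposes the space into an orthogonal sum of $r'$ blocks $\langle u_a,u_a^*,v_a,v_a^*\rangle$ and some further hyperbolic planes.

We define a bilinear form $\beta$ as an orthogonal sum. On each block we put
\[
\beta(u_a^*,u_a)=\beta(v_a,v_a^*)=\beta(u_a^*,v_a^*)=\beta(v_a^*,u_a^*)=1,
\]
and $\beta=0$ on all other pairs of basis vectors. On each further plane we let $\beta$ have matrix $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Then $\beta+\beta^T=\Omega$, the left kernel of $\beta$ is $U$, and its right kernel is $V'$. For odd $n$ we let $R$ be the matrix of $\beta$ in the standard basis. For even $n$ we let $R$ be the unique R\'edei matrix such that $R^\flat$ is the matrix of $\beta$.
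\end{proof}

We fix such an $R$, and we let $\cE_0$ be the event $M\equiv R\bmod2$. It depends only on $(p_0,\dots,p_n)$.

\begin{proposition}\label{legendre}
We have $\PP(\cE_0)\geq2^{-(n+2)^2}$.
\end{proposition}

\begin{proof}
Let $d$ be a product of $b\geq1$ primes, taken from distinct sets $\cP_t$ with $t<s$. Call $d$ \emph{bad for $s$} if $|\EE_{p\in\cP_s}(\frac pd)|>2^{-n-1}$. For given $s$ and $b$ there are at most $Y^{b/2}$ bad $d$. Indeed, for $s\leq18r$ this follows from Lemma \ref{sieve} with $m=1$ and radical at most $Y^{2b}$. For $s>18r$, Lemma \ref{logfree} gives the bound $O(4^n)$.

Now choose $p_0,p_1,\dots$ successively as follows. At step $s$ we stop if some divisor of $p_0\cdots p_{s-1}$ is bad for $s$. Otherwise, by orthogonality, a proportion at least $2^{-s-1}$ of the $p\in\cP_s$ satisfies $(\frac p{p_t})=(-1)^{R_{st}}$ for all $t<s$. We then pick $p_s$ uniformly among these primes.

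Whatever happened before, a given prime is picked at step $s$ with probability at most $2^{s+1}/|\cP_s|\leq2^{n+1}Y^{-3/4}$. So the probability of stopping is at most
\[
(n+1)\sum_{b\geq1}Y^{b/2}\big(2^{n+1}Y^{-3/4}\big)^b\leq\frac12.
\]
Each completed tuple lies in $\cE_0$, and it is produced with probability at most $\prod_s2^{s+1}/|\cP_s|$. Hence $\PP(\cE_0)\geq\frac12\prod_{s=0}^n2^{-s-1}$.
\end{proof}

\subsection{Oscillation of the higher digits}
We write $\ee(x):=\exp(2\pi ix)$, viewed as a character of $\Q_2/\Z_2$. The next result is the heart of the paper.

\begin{proposition}\label{osc}
Let $1\leq j\leq k$ and $Q:=\{18r+1,\dots,18r+j\}$. Let $c_{st}$, for $s\neq t$, be integers satisfying the following conditions.\\
$(a)$ If $c_{st}$ is odd, then $s\in I$ and $t\in J$.\\
$(b)$ For at least $r$ values of $s$, some $c_{st}$ is odd.\\
$(c)$ If $s\in Q$ and $t\in Q\cup I$, then $4\mid c_{st}$.\\
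Then the random variable $f:=\ee\big(2^{-j-1}\sum_{s\neq t}c_{st}M_{st}\big)$ satisfies $|\EE f|\leq Y^{-4\eta r}$.
\end{proposition}

\begin{proof}
\emph{Step 1: the top terms.} By equation (\ref{expansion}), $f$ is the product of the factors
\[
\ee\big(2^{-j-1}c_{st}(-2)^\nu\mu(p_{t_1},\dots,p_{t_\nu},p_t;y_{p_s})\big)
\]
over all sequences $(s,t_1,\dots,t_\nu,t)$ with $s\neq t$ and $\nu+v_2(c_{st})\leq j$. Write $f=f_1f_2f_3$. Here $f_1$ collects the sequences that omit an element of $Q$. Among the other sequences, $f_2$ collects those with no entry in $I$, and $f_3$ collects the rest.

A sequence counted in $f_3$ has at least $j+1$ entries in $Q\cup I$. So $\nu\geq j-1$ and $v_2(c_{st})\leq1$. If $c_{st}$ is odd, then $s\in I$ and $t\in J$ by $(a)$. This forces $\nu=j$, with $(t_1,\dots,t_j)$ an ordering of $Q$. If $v_2(c_{st})=1$, then $\nu=j-1$ and all entries lie in $Q\cup I$. By $(c)$ we get $s\in I$, and $(t_1,\dots,t_{j-1},t)$ is an ordering of $Q$. Write $q_i:=p_{18r+i}$ and $d_{si}:=c_{s,18r+i}/2$. We have shown that $f_3=\prod_{s\in I}(-1)^{\lambda_s(q;y_{p_s})}$, where
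\[
\lambda_s(q;y):=\sum_{\sigma\in\mathrm{Sym}(j)}\Big(\sum_{t\in J}c_{st}\,\mu(q_{\sigma(1)},\dots,q_{\sigma(j)},p_t;y)+d_{s\sigma(j)}\,\mu(q_{\sigma(1)},\dots,q_{\sigma(j)};y)\Big).
\]

\emph{Step 2: differencing.} Let $q'=(q_1',\dots,q_j')$ be an independent copy of $q=(q_1,\dots,q_j)$. For $\omega\in\{0,1\}^j$, let $q^\omega$ have $i$-th entry $q_i$ if $\omega_i=0$ and $q_i'$ if $\omega_i=1$. Let $\mathcal C$ denote complex conjugation. Applying Cauchy--Schwarz once for each $q_i$, and Jensen's inequality in the remaining variables, we obtain the box inequality (see for instance \cite{Gowers})
\begin{equation}\label{box}
|\EE f|^{2^j}\leq\EE\prod_{\omega}\mathcal C^{|\omega|}f(q^\omega).
\end{equation}
Each factor of $f_1$ has absolute value $1$ and is independent of some $q_i$. So $f_1$ cancels from the product.

Fix $q$, $q'$ and the primes $p_t$ with $t\notin Q\cup I$, and let $\Sigma$ be the set of all these primes. Assume for now that $q_i\neq q_i'$ for all $i$. We also condition on $(g_p)_{p\in\Sigma}$. The contribution of $f_2$ has absolute value $1$ and is a function of the $\bar y_p$ with $p\in\Sigma$. Moreover $\lambda_s(q^\omega;y_p)$ is a function of $\bar y_p$. By Lemma \ref{random}, the conditional expectation of the product in (\ref{box}) has absolute value at most
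\begin{equation}\label{product}
\prod_{s\in I}\Big|\EE_{p\in\cP_s}\,\EE_{\bar y_p}\,(-1)^{\sum_\omega\lambda_s(q^\omega;y_p)}\Big|.
\end{equation}

\emph{Step 3: reduction to Artin characters.} Fix $s\in I$ such that some $c_{st}$ is odd. Put $\Lambda:=\FF_2[Z_1,\dots,Z_j]/(Z_1^2,\dots,Z_j^2)$, let $\Gamma\subseteq\Lambda^\times$ be generated by the $1+Z_i$, and let $W:=\Lambda\rtimes\Gamma$. Define a character $\theta:\cF_\Sigma\to\Gamma$ and a $\theta$-cocycle $\psi:\cF_\Sigma\to\Lambda$ by
\[
\theta(x_{q_i})=\theta(x_{q_i'})=1+Z_i,\qquad\psi(x_{q_i})=\psi(x_{q_i'})=d_{si}Z_i,\qquad\psi(x_{p_t})=c_{st}\quad(t\in J),
\]
with all unspecified values on generators trivial. By equation (\ref{fox}), the coefficient of $z:=Z_1\cdots Z_j$ in $\psi(\bar y_p)$ is $\sum_\omega\lambda_s(q^\omega;y_p)$ modulo $2$.

Let $h:=(\psi,\theta):\cF_\Sigma\to W$. Its image surjects onto $\Gamma$ and contains $1\in\Lambda$, which generates $\Lambda$ as a $\Gamma$-module. So $h$ is surjective. Let $\Phi:W\to\{\pm1\}$ record the coefficient of $z$ in the $\Lambda$-component. Then the sign in the $s$-th factor of (\ref{product}) is $\Phi(h(\bar y_p))$. The element $z$ is central in $W$, and $\Phi(zw)=-\Phi(w)$ for all $w\in W$.

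Put $W_0:=h(\ker\pi_\Sigma)$, so that $h$ induces a surjection $G_\Sigma\to W/W_0$. By Lemma \ref{random} we have
\[
\EE_{\bar y_p}\Phi(h(\bar y_p))=\overline\Phi(\Frob_p),\qquad\text{where }\ \overline\Phi(x):=\EE_{w\in W}\,\EE_{w_0\in W_0}\,\Phi(wxw^{-1}w_0).
\]
This is a class function on $W/W_0$ that is bounded by $1$ and satisfies $\overline\Phi(zx)=-\overline\Phi(x)$. In particular it vanishes if $z\in W_0$. In any case it is a linear combination, with coefficients of absolute value at most $1$, of the characters of at most $|W|\leq4^E$ irreducible representations $\rho$ of $W/W_0$ with $\rho(z)=-1$.

View such a $\rho$ as an admissible representation of $G_\Q$. Its dimension is at most $[W:\Lambda]\leq E$. It is unramified at all primes other than the $q_i$, the $q_i'$ and the $p_t$ with $t\in J$. By (\ref{sizes}) its radical is therefore at most $Y^{2Kr}$. Finally, $z$ is the commutator of $h(x_{q_1})$ with $Z_2\cdots Z_j\in\Lambda$. Hence $\rho$ is ramified at $q_1$.

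\emph{Step 4: the large sieve.} Apply Lemma \ref{sieve} to each of the $16r$ sets $\cP_s$ with $s\in I$, for dimension at most $E$ and radical at most $Y^{2Kr}$. By our choice of $\delta$, each set gives at most $Y^r$ biased representations. Call a prime of $\cP_{18r+1}$ \emph{exceptional} if it ramifies in one of them. There are at most $16r\cdot Y^r\cdot2Kr\leq Y^{2r}$ exceptional primes. By (\ref{sizes}), the probability that $q_1$ is exceptional or that $q_i=q_i'$ for some $i$ is at most $(k+1)Y^{-r}$.

In all other cases, Step 3 and condition $(b)$ show that at least $r$ factors in (\ref{product}) are at most $4^EY^{-\delta}$. The remaining factors are at most $1$. We conclude that
\[
|\EE f|^{2^j}\leq(k+1)Y^{-r}+(4^EY^{-\delta})^r\leq Y^{-\delta r/2}.
\]
Since $2^j\leq E$, the proposition follows.
\end{proof}

\subsection{Effective equidistribution}
Lift bases of $U$ and $V$ to vectors $u_1,\dots,u_{r'}$ and $v_1,\dots,v_r$ with entries in $\{0,1\}$. Complete both families to $\Z_2$-bases by adding standard basis vectors. In these bases $M^\flat$ becomes
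\[
(u_a^TM^\flat v_b)_{a,b}=\begin{pmatrix}L_{11}&L_{12}\\L_{21}&L_{22}\end{pmatrix},
\]
where $L_{11}$ has size $r'\times r$ and $L_{22}$ is square. On the event $\cE_0$ the block $L_{22}$ is invertible and the other three blocks are even. There we define the even $r'\times r$ matrix
\[
B:=L_{11}-L_{12}L_{22}^{-1}L_{21}.
\]
Row and column operations, together with Proposition \ref{coker}, give
\begin{equation}\label{schur}
2\Cl(D)[2^\infty]\cong\coker(B).
\end{equation}

\begin{theorem}\label{equi}
For every even $r'\times r$ matrix $B_0$ we have
\[
\Big|2^{krr'}\,\PP\big(B\equiv B_0\bmod2^{k+1}\ \big|\ \cE_0\big)-1\Big|\leq Y^{-\eta r}.
\]
\end{theorem}

\begin{proof}
For $0\leq j\leq k$, let $\cE_j$ be the event that $\cE_0$ holds and $B\equiv B_0\bmod2^{j+1}$. For $j=0$ this agrees with the earlier definition. For $j\geq1$ we have
\[
\mathbf 1_{\cE_j}=\mathbf 1_{\cE_0}\cdot\EE_\alpha\,\ee\big(2^{-j-1}\langle\alpha,B-B_0\rangle\big),
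\]
where $\alpha$ runs over the $r'\times r$ matrices modulo $2^{j+1}$ and $\langle\,,\rangle$ is the entrywise pairing. The even $\alpha$ contribute exactly $2^{-rr'}\mathbf 1_{\cE_{j-1}}$.

Suppose that $\alpha$ has an odd entry. As $L_{12}$ and $L_{21}$ are even on $\cE_0$, we can write
\[
\mathbf 1_{\cE_0}\cdot\ee\big(2^{-j-1}\langle\alpha,B\rangle\big)=\ee\big(2^{-j-1}\langle\alpha,L_{11}\rangle\big)\cdot F,
\]
where $|F|\leq1$ and $F$ is a function of
\[
(M_{st}\bmod2)_{s<t},\qquad L_{12}\bmod2^j,\qquad L_{21}\bmod2^j,\qquad L_{22}\bmod2^{j-1}.
\]
These data range over an abelian group of order at most $2^{(k+1)(n+1)^2}$. We expand $F$ in the characters of this group, with coefficients of absolute value at most $1$. Each resulting term has the form $\ee(2^{-j-1}\sum_{s,t}\gamma_{st}M_{st})$, where
\[
\gamma=\sum_{a\leq r',\,b\leq r}\alpha_{ab}u_av_b^T+2\gamma^{(1)}+2\gamma^{(2)}+4\gamma^{(3)}+2^j\gamma^{(4)}.
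\]
Here the $\gamma^{(i)}$ are integer matrices. The matrix $\gamma^{(1)}$ is supported on the rows in $I$, the matrix $\gamma^{(2)}$ is supported on the columns in $J$, and $\gamma^{(4)}$ is strictly upper triangular. The row sums of $M$ vanish, so
\[
\sum_{s,t}\gamma_{st}M_{st}=\sum_{s\neq t}c_{st}M_{st}\qquad\text{with }c_{st}:=\gamma_{st}-\gamma_{ss}.
\]

We check the conditions of Proposition \ref{osc}. Since $I\cap J=\emptyset$, all $\gamma_{ss}$ are even. Hence $(c_{st})$ is congruent modulo $2$ to $\sum\alpha_{ab}u_av_b^T$, which gives $(a)$. The latter matrix is non-zero modulo $2$ and its columns lie in $U$. So $(b)$ follows from Lemma \ref{code}. Now let $s\in Q$ and $t\in Q\cup I$, allowing $t=s$. Then $\gamma_{st}=4\gamma^{(3)}_{st}+2^j\gamma^{(4)}_{st}$. This is divisible by $4$ if $j\geq2$. If $j=1$, then $t\leq s$ and thus $\gamma^{(4)}_{st}=0$. This gives $(c)$.

It follows that
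\[
\big|\PP(\cE_j)-2^{-rr'}\PP(\cE_{j-1})\big|\leq2^{(k+1)(n+1)^2}Y^{-4\eta r}\leq Y^{-2\eta r}.
\]
Iterating, we get $|\PP(\cE_k)-2^{-krr'}\PP(\cE_0)|\leq2Y^{-2\eta r}$. We divide by $2^{-krr'}\PP(\cE_0)$ and use Proposition \ref{legendre} to finish the proof.
\end{proof}

\begin{remark}
If $Y_n$ is chosen as small as possible, then $|D|\leq2Y^{5Kr}$ throughout the box. The error in Theorem \ref{equi} is then at most $|D|^{-c}$, for some $c>0$ that depends on $k$ but not on $r$.
\end{remark}

\subsection{The least discriminant}
It remains to deduce the results of the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
Let $A$ have rank $r$ and exponent $E=2^k$. Let $B_0$ be the diagonal matrix whose entries are the orders of the cyclic factors of $A$. For the positive sign we append a zero row. If $B\equiv B_0\bmod2^{k+1}$, then $\coker(B)/2^{k+1}\coker(B)\cong A$. This group is killed by $2^k$, so $\coker(B)\cong A$ by Nakayama's lemma.

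Let $X\geq2Y^{5Kr}$. By (\ref{sizes}) we may take $Y_n:=X/(2\Pi_{n-1})$. The points of the box then give distinct fundamental discriminants $D$ of the required sign with $|D|\leq X$. The class group does not depend on the presentation. So equation (\ref{schur}), Theorem \ref{equi} and Proposition \ref{legendre} show that $2\Cl(D)[2^\infty]\cong A$ for a proportion at least $2^{-(n+2)^2-krr'-1}$ of these points. The box has at least $|\cP_n|\geq X/(8Y^{Kr}\log X)$ points. Hence there is an absolute constant $C_2$ such that
\begin{equation}\label{final}
N^\pm(A,X)\geq\frac X{\exp(E^{C_2}r^2)\log X}\qquad\text{for all }X\geq\exp(E^{C_2}r^2).
\end{equation}

Finally, $|\mathrm{End}(A)|\geq2^{r^2}$. If $A$ has $r_i$ cyclic factors of order $2^i$, then
\[
\frac{|\Aut(A)|}{|\mathrm{End}(A)|}=\prod_i\prod_{l=1}^{r_i}(1-2^{-l})\geq2^{-r}.
\]
Thus $2|\Aut(A)|\geq2^{r^2/2}$, and the theorem holds with $C=C_2+2$.
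\end{proof}

\begin{proof}[Proof of Corollary \ref{rank}]
Apply (\ref{final}) to $A=(\Z/2^{k-1}\Z)^r$. For every $r\geq1$ and each sign we obtain a field with $2^k$-rank equal to $r$ and $\log|D|\leq2^{C_2k}r^2$.
\end{proof}

\begin{remark}
Both results also hold for ordinary class groups. For $D>0$ the kernel of the map from the narrow to the ordinary class group is generated by the class of $(\sqrt D)$. Our discriminants are divisible by primes congruent to $3$ modulo $4$, so this class lies outside the principal genus. Hence the map is an isomorphism on the subgroups of doubles.
\end{remark}

\begin{thebibliography}{99}
\bibitem{Bombieri} E. Bombieri, \emph{Le grand crible dans la th\'eorie analytique des nombres}, Ast\'erisque 18 (1974).
\bibitem{CL} H. Cohen and H. W. Lenstra, Heuristics on class groups of number fields, in \emph{Number theory, Noordwijkerhout 1983}, Lecture Notes in Math. 1068, Springer, 1984.
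\bibitem{DMW} C. Dominguez, S. J. Miller and S. Wong, Quadratic fields with cyclic $2$-class groups, arXiv:1211.2605.
\bibitem{DK} W. Duke and E. Kowalski, A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations, \emph{Invent. Math.} 139 (2000).
\bibitem{Ellenberg} J. S. Ellenberg, Recent progress around Cohen--Lenstra heuristics, arXiv:2606.06024.
\bibitem{FK} \'E. Fouvry and J. Kl\"uners, On the $4$-rank of class groups of quadratic number fields, \emph{Invent. Math.} 167 (2007).
\bibitem{Fox} R. H. Fox, Free differential calculus I, \emph{Ann. of Math.} 57 (1953).
\bibitem{FW} E. Friedman and L. C. Washington, On the distribution of divisor class groups of curves over a finite field, in \emph{Th\'eorie des nombres (Quebec, 1987)}, de Gruyter, 1989.
\bibitem{Gerth} F. Gerth, The $4$-class ranks of quadratic fields, \emph{Invent. Math.} 77 (1984).
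\bibitem{Gerth2} F. Gerth, Extension of conjectures of Cohen and Lenstra, \emph{Exposition. Math.} 5 (1987).
\bibitem{Gowers} W. T. Gowers, Hypergraph regularity and the multidimensional Szemer\'edi theorem, \emph{Ann. of Math.} 166 (2007).
\bibitem{Koch} H. Koch, \emph{Galois theory of $p$-extensions}, Springer, 2002.
\bibitem{KP} P. Koymans and C. Pagano, Effective convergence of coranks of random R\'edei matrices, arXiv preprint, 2020.
\bibitem{KP2} P. Koymans and C. Pagano, On Stevenhagen's conjecture, arXiv:2201.13424.
\bibitem{KS} P. Koymans and A. Smith, Sums of rational cubes and the $3$-Selmer group, arXiv:2405.09311.
\bibitem{Lopez} A. Lopez, Imaginary quadratic fields with $2$-class group of type $(2,2^\ell)$, arXiv:1302.3453.
\bibitem{Morishita} M. Morishita, \emph{Knots and primes}, Springer, 2012.
\bibitem{Rademacher} H. Rademacher, On the Phragm\'en--Lindel\"of theorem and some applications, \emph{Math. Z.} 72 (1959).
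\bibitem{Redei} L. R\'edei, Arithmetischer Beweis des Satzes \"uber die Anzahl der durch vier teilbaren Invarianten der absoluten Klassengruppe im quadratischen Zahlk\"orper, \emph{J. Reine Angew. Math.} 171 (1934).
\bibitem{Smith} A. Smith, $2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture, arXiv:1702.02325.
\bibitem{Smith2} A. Smith, The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I, II, arXiv:2207.05674 and arXiv:2207.05143.
\bibitem{TZ} J. Thorner and A. Zaman, An unconditional $\mathrm{GL}_n$ large sieve, arXiv:1906.07717.
\bibitem{Waldspurger} J.-L. Waldspurger, Entrelacements sur $\mathrm{Spec}(\Z)$, \emph{Bull. Sci. Math.} 100 (1976).
\end{thebibliography}

\end{document}
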